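\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\I}{\sqrt{-1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ot}{\otimes}
\newcommand{\vt}{\vartheta}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\str}{\operatorname{str}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\frg}{\mathfrak g}
\newcommand{\frl}{\mathfrak l}
\newcommand{\fru}{\mathfrak u}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\mF}{\mathcal F}
\newcommand{\mH}{\mathcal H}
\newcommand{\mM}{\mathcal M}
\newcommand{\mO}{\mathcal O}
\newcommand{\mR}{\mathcal R}
\newcommand{\mS}{\mathcal S}
\newcommand{\ff}{\mathsf f}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
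\newtheorem{lem}[thm]{Lemma}

\title{Vassiliev invariants count flat $SU(2)$ connections\\ on knot complements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Vassiliev invariants of an arbitrary knot in $S^3$ determine, for all but finitely many meridian angles, the number of regular flat $SU(2)$ connections on its complement, together with their longitudinal holonomies and their Reidemeister torsions. In particular they determine the volume among hyperbolic knots whose canonical component contains a curve of $SU(2)$ characters. The proof uses the large color asymptotics of the quantum invariants associated with $\osp(4|2N)$. In these asymptotics Witten's amplitudes occur squared, and this prevents them from cancelling.

\medskip\noindent{\bf AMS Classification}\quad 57K16; 17B37, 57K31, 81Q20

\noindent{\bf Keywords}\quad Vassiliev invariants, flat connections, Reidemeister torsion, quantum supergroups, asymptotic expansions
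\end{abstract}

\section{Introduction}

The quantum invariants of knots and $3$--manifolds have two descriptions. In Witten's \cite{Witten} they are integrals over a space of connections, and stationary phase predicts that for large level they are governed by the flat connections. In that of Reshetikhin and Turaev \cite{RT} they are computed from a diagram by means of a quantum group, and no connection is in sight. For knots, the Taylor coefficients at $q=1$ of all these invariants are Vassiliev invariants \cite{BirmanLin}. It is not known whether Vassiliev invariants separate knots, so one would like to know which classical invariants they determine. The main positive result is the Melvin--Morton--Rozansky theorem \cite{BNG}. It recovers the Alexander polynomial, that is, the torsion of the \emph{abelian} flat connections.

For the non-abelian connections one has the asymptotic expansion conjecture (AEC) \cite{Andersen}, the volume conjecture \cite{MM} and the AJ conjecture \cite{AJ}. Hansen and Takata \cite{HT} put the asymptotics forward as a way of reading topology off the quantum invariants, and they extended Jeffrey's calculation for lens spaces \cite{Jeffrey} to all simple Lie algebras. Expansions for $SU(2)$ have since been established for further families. Among them are most surgeries on the figure eight knot \cite{CM}, Seifert homology spheres \cite{AHLMSS} and negative definite plumbed manifolds \cite{Murakami}.

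An expansion does not by itself allow one to recover the flat connections. Each connection contributes a square root of its torsion times a root of unity given by a spectral flow, so connections with the same Chern--Simons value may cancel. Moreover, degenerate connections may contribute terms of unknown size with the same phase.

In this paper we overcome both difficulties for knots. We show that two knots with the same Vassiliev invariants have, apart from finitely many meridian angles, the same number of regular flat $SU(2)$ connections with any prescribed boundary holonomy and any prescribed torsion, cf.\ Theorem~\ref{main}. The count is without signs. Nothing is assumed about the knots or about their other connections. It follows that Vassiliev invariants determine the volume among hyperbolic knots whose canonical component contains a curve of $SU(2)$ characters, and that they separate these knots up to finite ambiguity, cf.\ Corollary~\ref{volume}. Under a regularity assumption they also determine the signature function, cf.\ Corollary~\ref{signature}; compare the question raised in \cite{GarSig}. We know of no earlier theorem that recovers non-abelian connections on an arbitrary knot complement from quantum invariants. Our method gives no information about degenerate connections, or about components of the complex character variety without unitary points.

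The idea is to use the Lie superalgebras $\osp(4|2N)$. Since $\mathfrak{so}(4)=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$, their invariants behave like two copies of the $SU(2)$ theory \emph{at the same level}. The odd part couples a pair of connections $(\rho_1,\rho_2)$ through the $N$th power of the torsion of $\rho_1\ot\rho_2$. When the two boundary holonomies approach each other, this torsion tends to zero unless $\rho_1$ and $\rho_2$ tend to one and the same regular connection. For large $N$ only these diagonal terms survive. In each of them Witten's amplitude is squared, and its remaining sign cancels against the sign of the torsion.

That the odd part of a gauge supergroup contributes a torsion is familiar in physics \cite{RS}, \cite{MW}. The appearance of the Burau matrix as a limit of the braiding of Verma modules is due to Rozansky \cite{Rozansky} in the abelian case. Superalgebra invariants are known to contain information not present in the colored Jones polynomials \cite{GL}. Our analysis rests on Detcherry's formula for curve operators \cite{Det1}, which extends \cite{MP}. It is close in spirit to \cite{CM} and \cite{Det2}.

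Sect.~\ref{sec-flat} contains the statements and the facts we need about flat connections. In Sect.~\ref{sec-quantum} we express the $\osp(4|2N)$ invariants through the Kauffman bracket. In Sect.~\ref{sec-asym} we calculate the contribution of one connection, and in Sect.~\ref{sec-proof} we prove the main results. The appendix contains the proof of the algebraic result, Theorem~\ref{skein}.

\section{Flat connections on knot complements}\label{sec-flat}

Let $K\subset S^3$ be an oriented knot with meridian $\mu$ and longitude $\lambda$. We write $H^j(\sigma)$ for the cohomology of its exterior with coefficients in a representation $\sigma$. Let $R(K)$ be the compact semi-algebraic set of conjugacy classes of representations of the knot group in $SU(2)$, regarded as the unit quaternions. If $\rho(\mu)\ne\pm1$, we may arrange that $\rho(\mu)=e^{\I\theta}$ and $\rho(\lambda)=e^{\I\varphi}$ with $0<\theta<\pi$. We call $\theta$ the \emph{angle} and $(\theta,\varphi)$ the \emph{boundary value} of $\rho$.

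An irreducible $\rho$ has $\dim H^1(\Ad\rho)\ge1$, and if equality holds then $R(K)$ is a smooth arc near $\rho$. We call $\rho$ \emph{transverse} if equality holds and the angle is a local parameter on this arc. We then write $\rho[\vt]$ for the nearby point of angle $\vt$. We call $\rho$ \emph{regular} if moreover $d\varphi/d\theta\neq0$.

Let $\rho_1\ot\rho_2$ be the representation $v\mapsto\rho_1v\rho_2^{-1}$ on the quaternions. When the angles of $\rho_1$ and $\rho_2$ differ, let $T(\rho_1,\rho_2)$ be its Reidemeister torsion, given by (\ref{wada}) below. There is no sign ambiguity, since the image lies in $SO(4)$. For regular $\rho$ put
$$
\T(\rho)=\lim_{\vt\to\theta}T(\rho,\rho[\vt]).
$$
The proof of Lemma~\ref{diag} shows that this limit exists and is nonzero. It also shows that, up to the usual conventions of sign and inversion, $\T(\rho)$ is the torsion of $\Ad\rho$ relative to the longitude \cite{Porti}.

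\begin{thm}\label{main}
Let $K$ and $K'$ be knots with the same complex valued Vassiliev invariants. Then for all but finitely many $\theta$, and for all $\varphi$ and $t$, the sets $R(K)$ and $R(K')$ contain the same number of regular classes $\rho$ with boundary value $(\theta,\varphi)$ and $\T(\rho)=t$.
\end{thm}

A canonical component of a hyperbolic knot is a component of the $SL(2,\C)$ character variety containing a discrete faithful character. Let $\mathcal K$ be the class of hyperbolic knots for which such a component contains infinitely many $SU(2)$ characters. This condition is studied in \cite{CRS}, where it is reported for a large number of examples.

\begin{cor}\label{volume}
If $K\in\mathcal K$, and $K'$ is any hyperbolic knot with the same Vassiliev invariants, then $\vol(K')\ge\vol(K)$. Hence on $\mathcal K$ the Vassiliev invariants determine the volume, and they determine the knot up to finitely many possibilities.
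\end{cor}

\begin{cor}\label{signature}
Let $K$ and $K'$ have the same Vassiliev invariants, and assume that all but finitely many irreducible classes in $R(K)$ and $R(K')$ are regular. Then their Levine--Tristram signatures agree away from the roots of the Alexander polynomial.
\end{cor}

\paragraph{Braids and torsion}
Write $K$ as the closure of a braid $\beta$ on $b\ge3$ strands. The $j$th generator of the braid group acts on $b$--tuples of elements of any group by $(x_j,x_{j+1})\mapsto(x_jx_{j+1}x_j^{-1},x_j)$. Representations of the knot group are the tuples fixed by $\beta$. A representation $\sigma$ on a vector space $V$ gives a complex
\begin{equation}\label{complex}
V\xrightarrow{\ d_0\ }V^b\xrightarrow{\ d_1\ }V^b\xrightarrow{\ d_2\ }V .
\end{equation}
Here $d_0v=((1-x_i)v)_i$, $d_2u=\sum x_1\cdots x_{i-1}u_i$, and $1-d_1$ is the Fox matrix of $\beta$. Omitting the last coordinate identifies $\ker d_2$ with $V^{b-1}$, and $V\to V^b\to V^{b-1}$ computes $H^*(\sigma)$. Let $W(\sigma)$ be the determinant of $d_1$ with its last block row and column removed. Write $W(\rho_1,\rho_2)=W(\rho_1\ot\rho_2)$. Then, as in \cite{Wada},
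\begin{equation}\label{wada}
T(\rho_1,\rho_2)=\frac{W(\rho_1,\rho_2)}{\det(1-x_b)}=\frac{W(\rho_1,\rho_2)}{(2\cos\theta_1-2\cos\theta_2)^2}.
\end{equation}

Let $C\cong S^2$ be the conjugacy class of $\rho(\mu)$, and give $C^b$ the product of the area forms, which is braid invariant. Let $\mathbf n_i$ be the unit axis of $x_i$. For $\sigma=\Ad\rho$ with $\rho$ irreducible, (\ref{complex}) has the subcomplex
\begin{equation}\label{sub}
\su(2)\to T_xC^b\xrightarrow{\ 1-d\beta\ }T_xC^b\to\su(2),\qquad T_xC^b=\textstyle\bigoplus_i\mathbf n_i^\perp .
\end{equation}
The quotient complex is $1-\pi\colon\R^b\to\R^b$, where $\pi$ is the $b$--cycle underlying $\beta$. Let $D(\rho)$ be the determinant of $1-d\beta$ from $T_xC^b/\su(2)$ to $T_xC^b\cap\ker d_2$, with respect to the induced volume forms. The long exact sequence shows that $D(\rho)\ne0$ if and only if $\rho$ is transverse.

\begin{lem}\label{diag}
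If $\rho$ is regular, then $\T(\rho)=c_0\,\dfrac{d\varphi}{d\theta}\,D(\rho)$, where $c_0\neq0$ depends only on $b$ and $\theta$.
\end{lem}

\begin{proof}
Consider $\rho\ot\rho[\theta+\delta]$. For $\delta=0$ this is $\R\oplus\Ad\rho$. It has $H^0=\R1$, $H^1=\R a\oplus\R u$ and $H^2=H^2(\Ad\rho)$, where $a$ is the abelianization and $u$ is the derivative of $\rho[\vt]$. The derivative in $\delta$ of the differential induces the cup product with $u$, up to sign. Thus $1\mapsto\pm u$ and $a\mapsto\pm a\cup u$. The two determinants whose quotient is the torsion therefore acquire one factor $\delta$ each. The limit is the torsion of $\R$ with bases $1,a$, which is $1$, times the torsion of $\Ad\rho$ with bases $u$, $a\cup u$.

We compute the latter from (\ref{sub}), which contributes $D(\rho)$, and the quotient complex. The class $u$ maps to $(1,\dots,1)\in\ker(1-\pi)$. The sum of the coordinates identifies $\operatorname{coker}(1-\pi)$ with $\R$, and with these bases the quotient has torsion $1$. The $2$--cells in (\ref{complex}) are the tubes around the strands. So this sum is the evaluation on the boundary torus against the parallel section $\mathbf n$. On $a\cup u$ it equals $\pm\la u(\lambda),\mathbf n\ra=\pm d\varphi/d\theta$. All the signs depend only on $b$.
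\end{proof}

\paragraph{Generic angles}
The boundary values of $R(K)\cup R(K')$ form a semi-algebraic set of dimension one \cite{CCGLS}. We call $\theta$ \emph{generic} if the following conditions hold.
\begin{itemize}
\item[(i)] The number $\theta/\pi$ is irrational.
\item[(ii)] Near $\theta$ the set of boundary values is a finite disjoint union of graphs of analytic functions.
\item[(iii)] For both knots, every irreducible class of angle $\theta$ with $\dim H^1(\Ad\rho)=1$ is transverse.
\end{itemize}
By Sard's theorem for semi-algebraic maps, only countably many angles are not generic.

Fix a generic $\theta$ and one of the graphs, $\varphi_0$, with $\varphi_0'(\theta)\neq0$. It misses the line $\varphi=0$, so all classes over it are irreducible. Let $\mR\subset R(K)$ be the finite set of transverse classes with boundary value $(\theta,\varphi_0(\theta))$. These are exactly the regular classes with that boundary value.

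\begin{lem}\label{offdiag}
There is $\kappa\in(0,1)$ with the following property. Let $\rho_1,\rho_2\in R(K)$ lie over the graph $\varphi_0$ and have angles $\theta$ and $\theta+\delta$, with $\delta>0$ small. Unless $\rho_1\in\mR$ and $\rho_2=\rho_1[\theta+\delta]$, we have $W(\rho_1,\rho_2)=O(\delta^{2+\kappa})$, uniformly.
\end{lem}

\begin{proof}
The supremum of $|T|$ over the pairs in question is a semi-algebraic function of $\cos(\theta+\delta)$. By (\ref{wada}) it suffices to show that it tends to $0$. Take a sequence of such pairs with $\delta\to0$, converging to $(\rho,\rho')$. Note that $|T|$ is the product of the singular values of $d_1\colon V^b\to V^{b-1}$ divided by the product of those of $d_0$.

Suppose $\rho\ne\rho'$. Then $H^0(\rho\ot\rho')=0$, so the singular values of $d_0$ are bounded below. The boundary values of $\rho$ and $\rho'$ agree, so $\rho\ot\rho'$ has nonzero $H^1$ on the boundary torus. By duality half of it comes from $H^1(\rho\ot\rho')$. Since the Euler characteristic vanishes, $H^2(\rho\ot\rho')\ne0$. Thus a singular value of $d_1$ tends to $0$, and so does $T$.

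Suppose $\rho=\rho'$. Then $\rho\notin\mR$, for otherwise the pairs would eventually be of the excluded kind. Hence eventually $\rho_1\notin\mR$, and $\dim H^2(\rho_1\ot\rho_1)=\dim H^1(\Ad\rho_1)\ge2$. Three singular values of $d_0$ are bounded below. The fourth is
$$
\varepsilon=\min_{|v|=1}\Big(\sum_i|\rho_1(x_i)-v\rho_2(x_i)v^{-1}|^2\Big)^{1/2},
$$
which tends to $0$. After conjugating $\rho_2$ by the minimizing $v$, the map $d_1$ is within $O(\varepsilon)$ of the map $d_1$ for $\rho_1\ot\rho_1$. So two of its singular values are $O(\varepsilon)$, and $T=O(\varepsilon)$.
\end{proof}

\paragraph{The punctured sphere}
Let $\Sigma$ be the sphere with $2b$ punctures which separates $b$ nested caps from the rest of the closed braid. Let $\vt$ be near $\theta$, and let $C$ now be the class of angle $\vt$. Let $\mM$ be the space of irreducible classes on $\Sigma$ whose holonomies $y_1,\dots,y_b,x_b^{-1},\dots,x_1^{-1}$ around the punctures lie in $C$. It is a symplectic manifold of dimension $2d$, $d=2b-3$, depending smoothly on $\vt$.

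The two tangles define the Lagrangians $L=\{y=x\}$ and $L'=\{y=\beta(x)\}$. Each is a copy of the irreducible part of $C^b/SO(3)$, which is connected. So each carries the quotient volume form $\nu$, which we normalize to have mass $1$.

The triangulations of the $2b$--gon give finitely many pants decompositions of $\Sigma$. Let $U_0,U_1,\dots\subset\mM$ be the corresponding sets of classes which are irreducible on every pair of pants. Goldman's twist flows \cite{Goldman} give action-angle coordinates on $U_i$, identifying it with the product of an open polytope and a torus.

\begin{lem}\label{charts}
{\rm(a)} The $U_i$ cover $\mM$, and $\mM\setminus U_i$ has codimension at least $2$. Hence $\mM$ and all intersections of the $U_i$ are connected.

{\rm(b)} At a transverse $\rho\in L\cap L'$, the form $\nu\wedge\nu$ on $T_\rho L'\oplus T_\rho L$ is $c_1/D(\rho)$ times the Liouville form, where $c_1\ne0$ depends only on $b$ and $\vt$.

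{\rm(c)} Consider the simple curves $\gamma\subset\Sigma$ which bound a disc, on the side of the caps, meeting the caps once. The Hamiltonian vector fields of the functions $\tr\gamma$ preserve $L$ and $\nu$, and they span every tangent space of $L$.
\end{lem}

\begin{proof}
(a) Let $g_1\cdots g_k=1$, $k\ge4$, with the $g_i$ non-central and not all commuting. We claim that some cyclically adjacent pair does not commute, while the remaining elements do not all commute. Say $g_1g_2\ne g_2g_1$. If $g_3,\dots,g_k$ have a common axis, then neither $g_1$ nor $g_2$ has this axis, and the pair $g_2,g_3$ will do. Replacing the pair by its product and repeating, we find a triangulation whose chart contains the given class.

The tuples representing points of $\mM$ form a manifold of dimension $4b-3$. For $j\ge2$ the fibers of the product map $C^j\to SU(2)$ have dimension at most $2j-3$. The only exception is $j=2$ with a central value, where the bound is $2$. So the tuples with a central diagonal form a set of dimension at most $4b-5$. A tuple with an abelian pair of pants with non-central boundaries is specified by an axis, two angles and points in three fibers. This gives at most $2+2+(4b-9)=4b-5$ parameters. A boundary which is a single puncture adds one to the fiber count but fixes one angle.

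(b) The quotient of the product form on $C^{2b}$ is invariant under the twist flows. These flows span $T\mM$, so the quotient form is a constant multiple of the Liouville form. The map $(\dot y,\dot x)\mapsto\dot x-\dot y$ identifies $T_\rho\mM/T_\rho L$ with $T_xC^b\cap\ker d_2$. On $T_\rho L'$ it is $1-d\beta$.

(c) Place the caps side by side, with holonomies $x_1,x_1^{-1},\dots,x_b,x_b^{-1}$. Join the disc cutting off the $j$th cap, by a band, to a small disc around an end of another cap. The band can be chosen so that the meridian $z$ of the small disc is $x_i$ or $x_kx_ix_k^{-1}$, for any $i,k\ne j$. The twist flow rotates $x_j$ about the axis of $z$ at constant speed and fixes the other entries. Since $\vt\ne\pi/2$, these axes span $\R^3$ unless all $x_i$ with $i\neq j$ commute. As $b\ge3$, this happens for at most one $j$, and that $x_j$ can be held fixed by means of $SO(3)$. So the fields span. Any disc as in (c) splits the tangle into two trivial tangles. In an adapted basis of meridians its flow again rotates some entries about the axis of another one, so it preserves $\nu$.
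\end{proof}

\section{Quantum invariants for the orthosymplectic Lie superalgebras}\label{sec-quantum}

Put $q=e^h$. Let $\mS(\Sigma)$ be the Kauffman bracket skein algebra of $\Sigma$ over the ring $\C\{h\}$ of convergent series, with Kauffman variable $-e^{h/2}$. We give each link component a factor $-1$, so that the bracket is the invariant of the $2$--dimensional $U_h(\mathfrak{sl}_2)$--module. The algebra is generated by finitely many simple curves \cite{Bullock}. Modulo $h$ it is the coordinate ring of the $SL(2,\C)$ character variety, a curve going to its trace \cite{PS}. We write $f_0$ for the reduction of $f$.

Let $\mS$ be the skein algebra of the disc containing the first $b$ punctures, and let $\mS^{(2)}=\mS\ot\mS$. For $f\in\mS$, let $J_n(K;f)$ be the invariant of the zero framed knot $K$, colored by the $n$--dimensional module $V_n$, together with $f$ placed at the top of the braid. Thus $J_n(K;1)$ is the colored Jones polynomial, which is the quantum integer $[n]$ for the unknot. Put $J_{n_1,n_2}=J_{n_1}\ot J_{n_2}$ on $\mS^{(2)}$. For $u\in\mS^{(2)}$ we define ideals
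$$
\mF_k(u)=\sum_{9a+c\ge k}h^a\,\mS^{(2)}u^c .
$$
They are two-sided and $\mF_k\mF_l\subset\mF_{k+l}$, because $\mS^{(2)}$ is commutative modulo $h$.

We use the simple roots $\delta_1-\delta_2,\dots,\delta_N-\epsilon_1,\ \epsilon_1-\epsilon_2,\ \epsilon_1+\epsilon_2$ of $\osp(4|2N)$, with $(\epsilon_i,\epsilon_i)=1=-(\delta_i,\delta_i)$. The last two generate $\mathfrak{so}(4)$. Add $2(\delta_1+\dots+\delta_N)$ to the highest weight of $V_{n_1}\ot V_{n_2}$. The simple module with this highest weight is finite dimensional \cite[Theorem 8]{Kac}. By \cite[Theorem 1.2]{Geer} it deforms to a highest weight module $X_N$, with the same character, over the ribbon Hopf superalgebra $U_h(\osp(4|2N))$ of \cite{Yamane}. Let
$$
\tau_N(K;n_1,n_2)\in\C[[h]]
$$
be the scalar by which the zero framed long knot acts on $X_N$. The braiding is symmetric modulo $h$, so the coefficients of $\tau_N$ are Vassiliev invariants. They are the only ones used in the proof of Theorem~\ref{main}.

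\begin{thm}\label{skein}
There is $w\in\mS^{(2)}$ with $w_0=W$ on $R(K)\times R(K)$, and for each $N$ there is $F_N\in w^N+\mF_{N+1}(w)\ot_{\C\{h\}}\C[[h]]$, such that for all $n_1,n_2\geq 1$
$$
[n_1][n_2]\,\tau_N(K;n_1,n_2)=J_{n_1,n_2}(K;F_N).
$$
\end{thm}

The proof is in the appendix. We shall use the theorem in the following form.

\begin{cor}\label{G}
Let $K$ and $K'$ have the same Vassiliev invariants. Let $l\in\Z$, and let $P$ be a polynomial. Then there is $p\in\mS^{(2)}$ with
$p_0(\rho_1,\rho_2)=P(\tr\rho_1(\lambda\mu^l))\,P(\tr\rho_2(\lambda\mu^l))$ on $R(K)\times R(K)$, and there are elements
$$
G_N\in\big(p^Nw^N+\mF_{N+1}(w)\big)\cap\mF_N(p),
$$
as well as corresponding elements $p',G_N'$ for $K'$, such that
$$
J_{n_1,n_2}(K;G_N)=J_{n_1,n_2}(K';G'_N).
$$
This identity holds for all $n_1,n_2$, on a disc around $h=0$ which is independent of $n_1,n_2$.
\end{cor}

\begin{proof}
Write $F_N=w^N+\sum c_jf_j$ with $f_j\in\mF_{N+1}(w)$ and $c_j\in\C[[h]]$, and similarly for $K'$. The identities $J_{n_1,n_2}(K;F_N)=J_{n_1,n_2}(K';F_N')$ form a linear system over the Noetherian ring $\C\{h\}$ in the finitely many unknowns $c_j,c_j'$. Since $\C[[h]]$ is faithfully flat over $\C\{h\}$, the system has a convergent solution. We use it to redefine $F_N$ and $F'_N$. The values of $J_n$ on links are entire in $h$, so the identities hold on a fixed disc.

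For $f\in\mS$, let $\Lambda f$ be obtained by adding the $l$--framed parallel of $K$. With $t_n=q^{(n^2-1)/2}$ and $J_0=0$, the rule $V_2\ot V_n=V_{n+1}\oplus V_{n-1}$ gives
\begin{equation}\label{shift}
t_n^l\,J_n(K;\Lambda f)=t_{n+1}^l\,J_{n+1}(K;f)+t_{n-1}^l\,J_{n-1}(K;f).
\end{equation}
To define $\Lambda f$ as an element of $\mS$, use the skein algebra $\mathcal T$ of tangles with $b$ top and $b$ bottom ends in a collar of the boundary of the disc. Adding a strand along each puncture, with its ends drawn out to the collar, is a homomorphism $\iota\colon\mS\to\mathcal T$. Then $\Lambda f$ is the closure, inside the collar, of $\iota(f)Y$, where $Y$ is a fixed tangle determined by $\beta$ and $l$.

Crossing changes are trivial modulo $h$. So $\iota(f)$ is congruent modulo $h\mathcal T$ to $f$ with $b$ vertical strands in the collar, and such elements are central modulo $h$. Let $\Lambda_1,\Lambda_2$ denote $\Lambda$ acting on the two factors of $\mS^{(2)}$. Multiplying out, we obtain for every $u$
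$$
\Lambda_if\equiv(\Lambda_i1)f\mod\mF_{k+1}(u),\qquad f\in\mF_k(u).
$$
Put $p=P(\Lambda1)\ot P(\Lambda1)$ and $G_N=(P(\Lambda_1)P(\Lambda_2))^NF_N$. Taking $u=w$ and $u=p$ gives the two memberships. The identity between $K$ and $K'$ is preserved by (\ref{shift}).
\end{proof}

\section{The asymptotic contribution of a flat connection}\label{sec-asym}

From now on $h=\I\hbar$ with $\hbar=\pi/r$. The color $n$ is odd, and $\vt=\hbar n$ stays in a small neighborhood of the generic angle $\theta$. All estimates are for $r\to\infty$ and are uniform in $\vt$.

Let $\mH$ be the Hilbert space of the $SU(2)$ TQFT for $\Sigma$ with all punctures colored by $V_n$ \cite{BHMV}. The algebra $\mS(\Sigma)$ acts on $\mH$, and simple curves act by self-adjoint operators of norm at most $2$. Let $\psi$ be the unit vector defined by the caps, and let $\psi'$ be its image under $\beta$. Then
\begin{equation}\label{pairing}
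J_n(K;f)=\omega_0\,[n]^b\la f\psi',\psi\ra,
\end{equation}
where the framing correction $\omega_0$ has modulus $1$ and does not depend on $f$.

Each chart $U_i$ gives an orthonormal basis $e_c$ of $\mH$, indexed by the admissible colorings $c\in(1+2\Z)^d$ of its pants curves. We use Detcherry's theorem \cite{Det1} in the following form. For a simple curve $\gamma$, and for $\hbar c$ in a compact subset of the open polytope,
\begin{equation}\label{det}
\gamma\,e_c=\sum_kF_k(\hbar c,\vt,\hbar)\,e_{c+k},\qquad F_k(I,\vt,\hbar)=f_k(I+\tfrac12\hbar k,\vt)+O(\hbar^2).
\end{equation}
The sum is finite, the $F_k$ are smooth, and the $f_k$ are the Fourier coefficients of $\tr\gamma$ in action-angle coordinates on $U_i$. The ratio $n/r$ need not be kept fixed. Indeed, the $F_k$ are explicit expressions obtained from the fusion rules, which are smooth in the colors of the punctures as well. The sign cocycle of \cite{Det1} is trivial for odd colors.

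After a Fourier transformation, (\ref{det}) says that on $U_i$ the curve $\gamma$ is a semiclassical pseudodifferential operator on a torus. Its principal symbol is $\tr\gamma$, and its subprincipal symbol vanishes. (The odd lattice contributes a fixed flat bundle with holonomy $\pm1$.)

For a transverse $\rho$ of angle $\theta$, fix a chart containing it. Fix a self-adjoint pseudodifferential cutoff $Q_\rho$ in this chart which is microlocally $1$ near $\rho$, and whose support contains no point of $L\cap L'$ other than $\rho[\vt]$.

\paragraph{Localization}
The charts miss the abelian classes, and $L\cap L'$ may be arbitrarily singular. We therefore need a localization which uses only the algebra. Fix simple curves $A_1,\dots,A_s$ generating $\mS(\Sigma)$. We include a meridian, the pants curves of the charts, and curves representing all $x_ix_j^{\pm1}$ on $L$. Their traces embed $R(K)$ and $\mM$ in the cube $[-2,2]^s$.

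We say that an operator $\Pi$ is \emph{localized at} $a\in\R^s$ if $\|m\Pi\|$ and $\|m\Pi^*\|$ are $O(\hbar^{k/2})$ for every monomial $m$ of degree $k$ in the $A_i-a_i$. The point $a$ may depend on $\hbar$, and the bounds are to be uniform in $a$.

\begin{lem}\label{local}
There is a decomposition $1=\sum_a\Pi_a$ into $O(\hbar^{-s/2})$ terms, with $\Pi_a$ localized at $a$, and there is $\kappa_0>0$, such that the following hold for each $f\in\mS(\Sigma)$.

{\rm(a)} $\la f\Pi_a\psi',\psi\ra=O(\hbar^\infty)$, unless $a$ is within $O(\hbar^{\kappa_0})$ of a point of $R(K)$ of angle $\vt+O(\hbar^{\kappa_0})$. If $\vt=\theta+O(\hbar)$, this point can be taken to have angle $\theta$.

{\rm(b)} If $\rho$ is transverse and $O_\rho\subset\R^s$ is a small ball around $\rho$, then
$$
\sum_{a\in O_\rho}\la f\Pi_a\psi',\psi\ra=\la fQ_\rho\psi',\psi\ra+O(\hbar^\infty).
$$
\end{lem}

\begin{proof}
Choose a real $\chi\in C_c^\infty(\R)$ whose integer translates sum to $1$. For $a\in\hbar^{1/2}\Z^s$ put $\chi_i=\chi(\hbar^{-1/2}(A_i-a_i))$ and $\Pi_a=\chi_1\cdots\chi_s$. This vanishes unless $a$ is within $O(\hbar^{1/2})$ of the cube.

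A $k$--fold commutator of $A_i$ with generators is $O(\hbar^k)$. By Fourier inversion and Duhamel's formula, a $k$--fold commutator of $(A_i-a_i)^j\chi_i$ with generators is $O(\hbar^{(j+k)/2})$. In a monomial, interchanging two letters produces an error with two letters fewer and a factor $h$. By induction on the degree we may therefore move the letters $A_1-a_1$ to the right and absorb them in $\chi_1$. We then commute the remaining letters past this factor and continue with $\chi_2$. The same argument applies to $\Pi_a^*$. So $\Pi_a$ is localized at $a$.

(a) Let $\Pi$ be localized at $a$. Let $E$ be a polynomial in the $A_i$ over $\C\{h\}$ with $E\psi'=0$, and suppose $|E_0(a)|\ge\hbar^{1/4}$. Then for every $k$
$$
\Pi\psi'=\Pi\,(1-E/E_0(a))^k\psi'=O(\hbar^{k/4}).
$$
If instead $E\psi=0$, the same argument gives $\Pi^*f^*\psi=O(\hbar^\infty)$. Links which are homotopic in a tangle complement agree modulo $h$ in its skein module. So we can choose finitely many such $E$ whose reductions define the characters of $\Sigma$ extending over both tangle complements. In addition, the meridian acts as $2\cos\vt$.

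A common zero in the cube with elliptic meridians is a real character. It therefore comes from $SU(2)$ or from $SL(2,\R)$ \cite[Proposition III.1.1]{MS}. If $x_i,x_j\in SL(2,\R)$ are elliptic with equal traces and distinct fixed points, then one of $x_ix_j^{\pm1}$ has trace greater than $2$. Hence the common zeros lie in $R(K)$. Now (a) follows from the \L ojasiewicz inequality.

(b) The operator $Q_\rho\Pi_a$ is localized at $a$, since $k$--fold commutators of $Q_\rho$ with generators are $O(\hbar^k)$. By the proof of (a), only points $a$ close to classes in $R(K)$ of angle near $\theta$ contribute to either side. It remains to see that $(1-Q_\rho)\Pi_a=O(\hbar^\infty)$ if $a$ is near $\rho$, and that $Q_\rho\Pi_a=O(\hbar^\infty)$ if $a$ is away from the support of $Q_\rho$.

Put $H=\sum(A_i-a_i)^2$, so that $H^k\Pi_a=O(\hbar^k)$. In the chart, $H$ is elliptic away from $a$. This disposes of every cutoff with compact support in the chart and away from $a$. The remaining part of $1-Q_\rho$ is a diagonal operator supported where $\hbar c$ is away from the actions of $\rho$. On its range the part of $H$ formed from the pants curves, which is diagonal, is bounded below. So this part is negligible too.
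\end{proof}

\paragraph{The leading term}
The next result is Witten's leading order formula, up to one sign for each connection and one common phase.

\begin{thm}\label{wkb}
For the transverse $\rho\in R(K)$ of angle $\theta$ there are smooth functions $S_\rho$ and $\alpha_\rho$ of $\vt$, with $S_\rho$ real, such that
$$
\la Q_\rho\psi',\psi\ra=\omega\,\hbar^{d/2}e^{\I S_\rho(\vt)/\hbar}\big(\alpha_\rho(\vt)+o(1)\big),\qquad\alpha_\rho(\vt)^2=\frac{c_2}{D(\rho[\vt])}.
$$
Here $\omega=\omega(\beta,r,n)$ has modulus $1$ and is independent of $\rho$, and $c_2>0$ depends only on $b$ and $\vt$. Moreover $\la mQ_\rho\psi',\psi\ra=O(\hbar^{(d+k)/2})$ for every monomial $m$ of degree $k$ in the $A_i-\tr\rho[\vt](A_i)$.
\end{thm}

\begin{proof}
We use the calculus of Lagrangian states with half-form symbols \cite{Duistermaat}, \cite{GS}, \cite{Zworski}. Let $\Lambda$ be a small piece of a Lagrangian in a chart, with a real volume form $\nu$. A \emph{model state} for $(\Lambda,\nu)$ is a classical Lagrangian state, depending smoothly on $\vt$, whose principal symbol has square $\nu$. For example, the symbol of $a(x)e^{\I\phi(x)/\hbar}$ has square $a^2dx$. On passing to a partial Fourier transform, the Maslov factor squares to the sign of the Jacobian, so this square is well defined.

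An \emph{admissible factor} is a function $\pm e^{\I S(\vt)/\hbar}(1+o(1))$ with $S$ real and smooth and with a constant sign. Two model states for $(\Lambda,\nu)$ agree to leading order up to an admissible factor. We recall two standard facts.

(A) Let $u$ have polynomially bounded norm. Suppose that near a point of $\Lambda$ it is annihilated by $\dim\Lambda$ operators whose principal symbols are real independent equations for $\Lambda$, and whose subprincipal symbols vanish. Suppose that their Hamiltonian flows preserve $\nu$. Then near this point $u=c\,u_0+O(\hbar^\infty)$, where $c$ is a number and $u_0$ is a model state depending only on the operators.

Indeed, a Fourier integral operator reduces the system to $\partial_ju=B_ju$ with $B_j$ of order zero. Substituting these equations into themselves replaces each $B_j$ by a multiplication operator, and one integrates along rays. The leading coefficient is given by the transport equation, which says that the symbol is invariant under the flows.

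(B) If $\Lambda'$ and $\Lambda$ meet transversally in one point, the inner product of model states is $\hbar^{d/2}e^{\I S/\hbar}(\alpha+O(\hbar))$. Here $S$ is real, and $\alpha^2$ is a universal constant times the ratio of $\nu'\wedge\nu$ to the Liouville form. This is the stationary phase formula.

\emph{Change of chart.} The change of basis $\Gamma_{ij}$ between two charts intertwines the curve operators. Apply (A) to its kernel, with the diagonal of $U_i\cap U_j$ and the Liouville form. We find that locally $\Gamma_{ij}$ is a number $\gamma_{ij}$ times a Fourier integral operator taking model states to model states. A coherent state in $U_j$ is localized at its center. By the argument for Lemma~\ref{local}(b), it is microlocalized at the same point in $U_i$. Since $\Gamma_{ij}$ is unitary, $|\gamma_{ij}|\to1$.

As $U_i\cap U_j$ is connected, the numbers $\gamma_{ij}$ at any two of its points differ by an admissible factor. Multiply the basis for each $U_i$ by one phase, so that $\gamma_{0i}$ is admissible. Evaluating $\Gamma_{ij}=\Gamma_{0i}^{-1}\Gamma_{0j}$ at a point of $U_0\cap U_i\cap U_j$, we see that all $\gamma_{ij}$ are admissible.

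\emph{The state $\psi$.} For the curves of Lemma~\ref{charts}(c) we have $(\gamma-2\cos\vt)\psi=0$. By (A), near each point of $L$ the vector $\psi$ is a number $c$ times a model state for $(L,\nu)$. Join two points of $L$ by a path and cover it by finitely many such neighborhoods. This shows that the numbers $c$ at the two points differ by an admissible factor, up to $O(\hbar^\infty)$.

We claim that $|c|\to1$. Along a subsequence, $\la f\psi,\psi\ra\to\int f_0\,d\mathfrak m$ for a probability measure $\mathfrak m$ on the cube. As in Lemma~\ref{local}, $\mathfrak m$ is carried by $L$ and finitely many abelian points. In a chart it is the semiclassical measure of $\psi$, namely $(\lim|c|^2)\,|\nu|$. Now the component of $\psi$ in which the first two punctures fuse to an admissible color $k$ has squared norm $[k]/[n]^2=O(\hbar)$. So $\mathfrak m$ has no atoms, and the claim follows.

Applying $\beta$, we obtain the same statements for $\psi'$ and $L'$. Let $\omega$ be the phase of $c'\bar c$, where $c$ and $c'$ are the numbers for $\psi$ and $\psi'$ at fixed base points. The formula now follows from (B) and Lemma~\ref{charts}(b), after absorbing a constant phase in $\omega$.

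Finally, the coefficient of $\hbar^j$ in the full symbol of $m$ vanishes to order $k-2j$ at $\rho[\vt]$. So stationary phase gives the last estimate.
\end{proof}

\section{Counting flat connections}\label{sec-proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $K$ and $K'$ as closed braids on the same number $b$ of strands. Fix a generic $\theta$ and a graph $\varphi_0$ with $\varphi_0'(\theta)\ne0$. Let $\mR$ and $\mR'$ be the corresponding sets of regular classes of $K$ and $K'$. Either of them may be empty.

Since $\theta/\pi$ is irrational, there is an integer $l$ such that $2\cos(\varphi+l\theta)$ separates the finitely many boundary values of angle $\theta$. Choose $P$ equal to $1$ at the value belonging to $\varphi_0$, and vanishing to order $3$ at the other values. Let $p$ and $G_N$ be as in Corollary~\ref{G}. By Lemma~\ref{offdiag}, all $\rho_1,\rho_2\in R(K)$ of angles $\theta$ and $\theta+\delta$ satisfy
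\begin{equation}\label{small}
\min\big(|w_0(\rho_1,\rho_2)|,\,|p_0(\rho_1,\rho_2)|\big)=O(\delta^{2+\kappa}),
\end{equation}
unless $\rho_1\in\mR$ and $\rho_2=\rho_1[\theta+\delta]$. We take $\kappa$ and $\kappa_0$ small enough for both knots.

\emph{Choice of level and colors.} Fix $\eta>0$ with $3\eta<\min(\kappa_0,1/9)$. Let $\delta\to0$ along a sequence and put $r_0=\lceil\delta^{-1/\eta}\rceil$. By Dirichlet's theorem on simultaneous approximation there is a multiple $r$ of $r_0$, with $r\le r_0\log r_0$, such that the numbers
$$
\frac{\theta}{2\hbar},\qquad\frac{\theta+\delta}{2\hbar},\qquad\frac{S_\rho(\theta)+S_\rho(\theta+\delta)}{2\pi\hbar}\quad(\rho\in\mR\sqcup\mR')
$$
are within $o(1)$ of integers. Then $\delta=\hbar^{\eta+o(1)}$, so $\hbar^{\kappa_0}$ and $\hbar^{1/9}$ are $o(\delta^3)$. There are odd $n_1,n_2$ such that the numbers $\vt_i=\hbar n_i$ satisfy
$$
\vt_1=\theta+\hbar+o(\hbar),\qquad\vt_2=\theta+\delta-\hbar+o(\hbar).
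$$
Since $S'_\rho(\theta)-S'_\rho(\theta+\delta)\to0$, Taylor's formula gives
\begin{equation}\label{phases}
e^{\I(S_\rho(\vt_1)+S_\rho(\vt_2))/\hbar}\to1 .
\end{equation}
None of these choices depends on $N$.

Let $\Psi$ and $\Psi'$ be the tensor products, for the two colors, of the vectors $\psi$ and $\psi'$. By (\ref{pairing}), $J_{n_1,n_2}(K;G_N)$ is a phase times $([n_1][n_2])^b$ times
\begin{equation}\label{sum}
\sum_{a,a'}\big\la G_N(\Pi_a\ot\Pi_{a'})\Psi',\Psi\big\ra .
\end{equation}

\emph{The off-diagonal and degenerate terms.} Let $F\in\mF_k(u)$. Expand $u$ as a polynomial in the generators around $(a,a')$. Since $\Pi_a$ and $\Pi_{a'}$ are localized, we get
\begin{equation}\label{bound}
\|F(\Pi_a\ot\Pi_{a'})\|=O\big((|u_0(a,a')|+\hbar^{1/9})^k\big).
\end{equation}
Consider a term of (\ref{sum}) in which $a$ and $a'$ do not lie in the same ball $O_\rho$, $\rho\in\mR$. By Lemma~\ref{local}(a) it is $O(\hbar^\infty)$, unless $(a,a')$ is within $o(\delta^3)$ of a pair of classes of angles $\theta$ and $\theta+\delta+o(\delta^3)$. Such a pair satisfies (\ref{small}). Since $G_N$ lies in both $\mF_N(w)$ and $\mF_N(p)$, the term is $O(\delta^{(2+\kappa)N})$ by (\ref{bound}). There are $O(\hbar^{-s})$ terms. So their sum is $o(\hbar^d\delta^{2N})$ as soon as
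\begin{equation}\label{Nlarge}
\eta\kappa N>s+d.
\end{equation}

\emph{The diagonal terms.} Let $\rho\in\mR$. By Lemma~\ref{local}(b), the terms with $a,a'\in O_\rho$ add up to $\la G_N(Q_\rho\ot Q_\rho)\Psi',\Psi\ra+O(\hbar^\infty)$. At the point $(\rho[\vt_1],\rho[\vt_2])$ we have $p_0=1+o(1)$ and, by (\ref{wada}),
$$
w_0=(2\delta\sin\theta)^2\big(\T(\rho)+o(1)\big).
$$
Expand $p$ and $w$ around this point and use the last estimate in Theorem~\ref{wkb}. The non-constant terms of $p^Nw^N$ contribute $O(\hbar^{d+1/2}\delta^{2N-2})$. The part of $G_N$ in $\mF_{N+1}(w)$ contributes $O(\hbar^d\delta^{2N+2})$. Both are $o(\hbar^d\delta^{2N})$. By Theorem~\ref{wkb} and (\ref{phases}), the constant term contributes a phase independent of $\rho$ and $N$ times
$$
\hbar^d(2\delta\sin\theta)^{2N}\Big(\frac{c_2\,\T(\rho)^N}{D(\rho)}+o(1)\Big).
$$

By Lemma~\ref{diag}, $\T(\rho)/D(\rho)=c_0\varphi_0'(\theta)$ is the same for all $\rho\in\mR$. This is where the signs disappear. We conclude that for $N$ as in (\ref{Nlarge})
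\begin{equation}\label{final}
\frac{J_{n_1,n_2}(K;G_N)}{([n_1][n_2])^b\,\hbar^d\,(2\delta\sin\theta)^{2N}}=\Omega\,c_0c_2\,\varphi_0'(\theta)\sum_{\rho\in\mR}\T(\rho)^{N-1}+o(1),
\end{equation}
where $|\Omega|=1$ and $\Omega$ does not depend on $N$.

The same formula holds for $K'$, with a phase $\Omega'$, and the left-hand sides are equal. Pass to a subsequence on which $\Omega'/\Omega$ tends to a limit $\zeta$. Then for all large $N$
$$
\sum_{\rho\in\mR}\T(\rho)^{N-1}=\zeta\sum_{\rho\in\mR'}\T(\rho)^{N-1}.
$$
The sequences $(t^{N})_{N\geq N_0}$, $t\ne0$, are linearly independent, and $|\zeta|=1$. So each $t$ occurs equally often on the two sides.

Every regular class of generic angle lies over a graph with nonzero derivative. The assertion of the theorem therefore holds for all generic $\theta$. The set of values $\cos\theta$ for which it fails is semi-algebraic and countable, hence finite.
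\end{proof}

\begin{proof}[Proof of Corollary~\ref{volume}]
A canonical component is a curve. By Thurston's Dehn surgery theory, $\dim H^1(\Ad\rho)=1$ at all but finitely many of its points, and $\tr\mu$ and $\tr\lambda$ are not constant on it. So infinitely many of its $SU(2)$ points are regular. By Theorem~\ref{main}, infinitely many of their boundary values occur for regular classes of $K'$.

Regular classes lie on one-dimensional components of the complex character variety. Hence there is a connected smooth algebraic curve $Y$ of pairs of characters of $K$ and $K'$ with the same peripheral eigenvalues. It covers all but finitely many points of the canonical component, and it contains a unitary pair. We remove from $Y$ the points where $\tr\mu=\pm2$.

The differential of the volume of a representation depends only on the peripheral eigenvalues \cite[Sect.~4.5]{CCGLS}, \cite{Dunfield}. Unitary representations have volume $0$. So the two volume functions agree on $Y$. The first takes values arbitrarily close to $\vol(K)$ in absolute value. The second is bounded in absolute value by $\vol(K')$ \cite{Francaviglia}. This proves the inequality, and equality follows by symmetry if $K'\in\mathcal K$.

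Finally, only finitely many hyperbolic manifolds have a given volume (J\o rgensen--Thurston), and knots are determined by their complements (Gordon--Luecke).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{signature}]
For all but finitely many $\theta$, every irreducible class of angle $\theta$ is regular. By Lemma~\ref{charts}(b), the intersection number of $L$ and $L'$ is then $\sum\operatorname{sign}D(\rho)$, up to a sign independent of the knot. By Lemma~\ref{diag} and Theorem~\ref{main}, this sum is the same for $K$ and $K'$ when $\theta$ is generic. The intersection number is the Casson--Lin invariant, which is half the signature at $e^{2\I\theta}$ \cite{HK}. The signature is locally constant away from the roots of the Alexander polynomial, which is common to the two knots.
\end{proof}

\section{Appendix. The proof of Theorem~\ref{skein}}

Put $\frg_i=\osp(4|2i)$, generated by the last $i+2$ simple roots, and let $E_i$ be the vector representation of $U_h(\frg_i)$. Thus $E_0=V_2\ot V_2$. We descend from $\frg_N$ to $\frg_0$ one step at a time, and each step produces one factor $W$. We work over $\C[[h]]$. Tensor products, flips and commutators are taken in the super sense.

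For $i<N$, let $X_i\subset X_{i+1}$ be the part on which the first $\delta$--coordinate of $\frg_{i+1}$ has its maximal value $2$. It is a highest weight $U_h(\frg_i)$--module which generates $X_{i+1}$, and $X_0=V_{n_1}\ot V_{n_2}$. The \emph{depth} of a vector is the amount by which this coordinate is below its maximum. By the Weyl group symmetry, depths in $X_{i+1}$ are at most $4$.

\paragraph{Induced modules}
Fix $i<N$ and put $\frg=\frg_{i+1}$ and $\frl=\mathfrak{gl}_1\oplus\frg_i$. The depth increasing nilradical is $\fru=V\oplus\C z$. Here $V$ is the vector representation of $\frg_i$ with reversed parity, and $[V,V]=\C z$ by means of the invariant form.

Let $\check R$ and $c$ be the braidings for $\frg$ and $\frl$. The universal $R$--matrix is triangular, and its depth preserving part is that of $\frl$ \cite{Yamane}. Thus
\begin{equation}\label{triang}
\check R_{Z,Z'}=c_{Z,Z'}+(\text{terms decreasing the depth in $Z$ and increasing it in $Z'$}).
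\end{equation}
Decompose $E=E_{i+1}$ by depth as $E^0\oplus E^1\oplus E^2$. Then $E^0$ has rank one, and $E^1=E^0\ot V$, where $V$ now denotes the deformed module. Write the component $E^1\ot Z\to Z\ot E^0$ of $\check R_{E,Z}$ as $h\,c_{E^0,Z}(1\ot\ff_Z)$. Then $\ff_Z\colon V\ot Z\to Z$ is $\frl$--linear and natural in $Z$. Modulo $h$ it is a nonzero multiple of the action of $V\subset\fru$. The hexagon identity gives
\begin{equation}\label{coprod}
\ff_{Z\ot Z'}=\ff_Z\ot1+(1\ot\ff_{Z'})(c_{V,Z}\ot1).
\end{equation}

Let $B\subset U_h(\frl\oplus\fru)$ be the algebra generated by the operators $\ff(v)$. By (\ref{coprod}) it lies in the algebra $B'$ of coinvariants of the projection onto $U_h(\frl)$. We have $U_h(\frl\oplus\fru)=B'\ot U_h(\frl)$ \cite{Radford}. By the PBW theorem, each graded piece of $B'$ is therefore free of the same rank as that of $U(\fru)$. Since $B$ reduces to $U(\fru)$, Nakayama's lemma gives $B=B'$.

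Let $X$ be any topologically free $U_h(\frg_i)$--module, with $\mathfrak{gl}_1$ acting by the weight $2$. By the above, the parabolically induced module is $M=B\ot X$ as an $\frl$--module. For $X=X_i$ it has $X_{i+1}$ as a quotient.

\paragraph{The monodromy algebra}
On $E_i\ot X^{\ot b}$ let $x_j$ be the following pure braid. The $E_i$--strand passes over the first $j$ other strands, returns under the $j$th, and then passes back over the rest. Let $\mO_i\subset U_h(\frg_i)^{\ot b}$ be the algebra generated by the matrix entries of the $x_j^{\pm1}$, cf.\ \cite{Alekseev}.

Conjugation by the braiding of the $X$--strands acts on $(x_1,\dots,x_b)$ by the formula in Sect.~\ref{sec-flat}. On $E_i\ot E_i\ot X^{\ot b}$ the braid relations take the form
$$
c^{\pm1}x_jc^{\pm1}x_k=x_kc^{\pm1}x_jc^{\pm1}
$$
with suitable signs, where $c=c_{E_i,E_i}$ is the flip modulo $h$. Hence $\mO_i/h\mO_i$ is commutative.

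In a tensor product of copies of $M$ and $E$, move all factors $B$ and $E$ to the left, over the factors $X$. In this \emph{normal form} the maps $\ff$ are constant, that is, they are matrices over $\C[[h]]$ independent of $X$. So are the braidings $c$ among the factors $B$ and $E$.

\begin{lem}\label{entries}
In normal form, $\check R_{E,M}$ is constant and equals the flip modulo $h$, and $\check R_{M,E}^{\pm1}$ has entries in $\mO_i$. The braid $\beta$ acts on $M^{\ot b}=B^{\ot b}\ot X^{\ot b}$ as $Y\beta_X$, where $\beta_X$ is its action on $X^{\ot b}$ and $Y$ has entries in $\mO_i$. All these entries are independent of $X$.
\end{lem}

\begin{proof}
Since $\check R$ commutes with $\ff$, (\ref{coprod}) gives
$$
\check R_{Z,Z'}(\ff_Z\ot1)=\ff_{Z'\ot Z}(1\ot\check R_{Z,Z'})-\check R_{Z,Z'}(1\ot\ff_{Z'})(c_{V,Z}\ot1).
$$
Both $M$ and $E$ are generated under $\ff$ by their parts of depth $0$. In each positive depth $\ff$ is given by a constant surjection, which has a constant right inverse. So the formula determines $\check R_{Z,Z'}$ recursively from its restriction to depth $0$ in $Z$, where it equals $c$ by (\ref{triang}).

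For $Z=E$ this initial value is constant in normal form. For $Z=M$ it is the monodromy of $E$ or $B$ around one $X$--strand, followed by $c_{X,X}$ if $Z'=M$. The monodromy of $B$ has entries in $\mO_i$, since each graded piece of $B$ is a free quotient of a tensor power of $V$. The statements about inverses follow from (\ref{triang}). Finally, every braiding is the flip modulo $h$.
\end{proof}

In particular, each $f\in\mO_{i+1}$ acts on $M^{\ot b}$ by a matrix $\iota(f)$ on $B^{\ot b}$ with entries in $\mO_i$.

\paragraph{Reduction of the trace}
Let $g$ be the group-like element of $U_h(\frg_N)$ used to close strands on the left. Let $\pi_0$ project the last tensor factor onto $X_0$. Restrict $g$ and $\beta$ to $X_i$ and $X_i^{\ot b}$, and put
$$
\omega_i(f)=\str_{X_i^{\ot b}}\big(g^{\ot b}\pi_0f\beta\big),\qquad f\in\mO_i .
$$
Let $B''$ be the part of $B^{\ot(b-1)}\ot1$ of depth at most $4(b-1)$. For $f\in\mO_{i+1}$, let $\Phi f\in\mO_i$ be the supertrace over $B''$ of the diagonal block of $g\,\iota(f)Y$. We claim that
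\begin{equation}\label{reduce}
\omega_{i+1}(f)=\omega_i(\Phi f).
\end{equation}

We may assume that $f$ preserves depth. Take $X=X_i$, and let $M'$ be the kernel of $M\to X_{i+1}$. Let $M_j\subset M^{\ot b}$ be the submodule with $M'$ in the $j$th place. The operator $g^{\ot b}\pi_0f\beta$ permutes the $M_j$ cyclically, and $\pi_0$ kills $M_b$. So this operator is nilpotent on $\sum M_j$. Its supertraces on $M^{\ot b}$ and $X_{i+1}^{\ot b}$ therefore agree in each depth, and they vanish in depths greater than $4(b-1)$.

Because of $\pi_0$, only the part with $1$ in the last factor $B$ contributes. On this part the passage to normal form is $\frl$--linear and does not involve the last strand. So it commutes with $g^{\ot b}\pi_0$. This proves (\ref{reduce}).

Note also that $\Phi$ takes invariant elements to invariant elements, since a left quantum trace of an $\frl$--linear map is $\frl$--linear.

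\paragraph{The classical limit}
The \emph{extra entries} in $\mO_i$ are the entries of the $x_j^{\pm1}-1$ outside the $4\times4$ block belonging to $E_0$. Let $A$ be the matrix obtained by composing, along $\beta$, the maps
\begin{equation}\label{burau}
(v_j,v_{j+1})\mapsto\big((1-x_j)v_j+x_jv_{j+1},\,v_j\big)
\end{equation}
and their inverses, for $4\times4$ matrices $x_j$. Let $A'$ be $A$ without its last block row and column. Fix a noncommutative polynomial $\widehat W$ in the entries of the $4\times4$ blocks of the $x_j^{\pm1}$ which lifts $\det(1-A')$. We use the same polynomial in every $\mO_i$.

\begin{lem}\label{limit}
Modulo $h$ and the extra entries, $\Phi1\equiv\widehat W$. On representations of the knot group, $\det(1-A')=W$.
\end{lem}

\begin{proof}
In the quotient, $B$ becomes $U(\fru)$. The monodromy acts on $U(\fru)$ by the automorphism which is $x_j$ on the odd subspace $\C^4\subset V$. It fixes the rest of $V$, and it fixes $z$ because $x_j$ preserves the invariant form.

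By the proof of Lemma~\ref{entries}, the matrix of an elementary braid commutes with the diagonal action of $U(\fru)$ and sends $1\ot y$ to $x_j(y)\ot1$. It therefore preserves the PBW filtration. On the associated graded algebra it is the automorphism which fixes $(v,v)$ and sends $(0,v)$ to $(x_jv,0)$. This is (\ref{burau}).

Count depth by a variable $t$. The supertrace on the symmetric algebra of $\fru^{b-1}$ is then $\det(1-tA')$, from the odd subspace, times the factors from the rest of $\fru$. On the rest, the matrix is a $b$--cycle with a row and a column removed. It is nilpotent, so these factors are $1$. As $\det(1-tA')$ has degree at most $4(b-1)$, the truncation to $B''$ loses nothing.

The substitution $u_j=(1-x_j)v_j$ turns (\ref{burau}) into the Fox matrix. This proves the second assertion when $1-x_j$ is invertible. The general case follows by scaling all $x_j$ and using continuity.
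\end{proof}

\begin{proof}[Proof of Theorem~\ref{skein}]
Give $\widehat W$ weight $1$, the extra entries weight $2$, and $h$ weight $9$. Let $\mF_k\subset\mO_i$ be spanned by the products of total weight at least $k$, with arbitrary elements of $\mO_i$ counted with weight $0$. Put $\mF_k=\mO_i$ for $k\le0$. Say that a matrix on $B^{\ot b}$ has weight at least $k$ if, for each $e$, its component increasing the depth by $e$ has entries in $\mF_{k+3e}$. These weights add under multiplication.

Let $f$ be an entry of $x_j^{\pm1}$ in $\mO_{i+1}$. Let $\bar f\in\mO_i$ be the corresponding entry of $\operatorname{diag}(1,x_j^{\pm1},1)$. The matrix $\iota(f)$ changes the depth by some $e$ with $|e|\le2$. By Lemma~\ref{entries} and (\ref{triang}), it is divisible by $h$ if $e>0$, and it is congruent to $\bar f\cdot1$ modulo $h$ if $e=0$. If $e<0$ it has weight at least $3$ by definition. In all cases
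$$
\iota(f)-\bar f\cdot1\quad\text{has weight at least }3 .
$$
Multiplying out, we see that $\iota(\widehat W^k)-\widehat W^k\cdot1$ has weight at least $k+2$. Likewise $\iota(\mF_{k+1})$ lies in $\mF_{k+1}\cdot1$ up to weight $k+2$. The matrix $Y$ preserves depth, and $\Phi1\in\widehat W+\mF_2$ by Lemma~\ref{limit}. Therefore
$$
\Phi\big(\widehat W^k+\mF_{k+1}\big)\subset\big(\widehat W^k+\mF_{k+1}\big)\big(\widehat W+\mF_2\big)+\mF_{k+2}\subset\widehat W^{k+1}+\mF_{k+2}.
$$
Starting from $1\in\mO_N$ and using (\ref{reduce}), we obtain an invariant element $F\in\widehat W^N+\mF_{N+1}$ of $\mO_0$ with $\omega_0(F)=\omega_N(1)$.

It remains to write $F$ as a skein. By Newton's identities, $\det(1-A')$ is a polynomial in traces of words in the $x_j$. Replacing each trace by an $E_0$--colored closed curve gives an element $w\in\mS^{(2)}$. Its image lies in $\mO_0$ and is congruent to $\widehat W$ modulo $h\mO_0$. By Lemma~\ref{limit}, $w_0=W$ on $R(K)\times R(K)$. Since $\mO_0$ is commutative modulo $h$, the difference $F-w^N$ is a finite sum of terms $h^aw^cf$ with $f\in\mO_0$ and $9a+c\ge N+1$.

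A product of $k$ matrix entries has the form $(\phi\ot1)\circ\mathsf t$. Here $\mathsf t\colon X^{\ot b}\to(E_0^*\ot E_0)^{\ot k}\ot X^{\ot b}$ is a tangle, and $\phi$ is a linear functional. The map $\phi\mapsto w^c(\phi\ot1)\mathsf t$ is equivariant for the adjoint action, and $F-w^N$ is invariant. Free $U_h(\mathfrak{so}(4))$--modules of finite rank are completely reducible over $\C[[h]]$. So we may replace every $\phi$ by its invariant component without changing $F$. That component is a $\C[[h]]$--linear combination of pairs of Temperley--Lieb diagrams. Hence $F$ is the image of an element of $w^N+\mF_{N+1}(w)\ot\C[[h]]$.

Finally, $\omega_N(1)$ is the framed long knot invariant times the trace of $g$ on $X_0$. On $X_0$ the braiding, the twist and $g$ differ from those of $\mathfrak{so}(4)$ by powers of $q$ independent of $n_1,n_2$. So the identity $\omega_N(1)=\omega_0(F)$ reads
$$
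[n_1][n_2]\,\tau_N(K;n_1,n_2)=q^{e}J_{n_1,n_2}(K;F),
$$
with $e$ depending only on $N$ and $\beta$. We take $F_N=q^eF$.
\end{proof}

\end{document}
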